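\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Ort}{\mathbf{O}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\tp}{^{\mathsf{t}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Pfister's theorem without denominators]{Pfister's theorem without denominators on compact real varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

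\begin{document}

\begin{abstract}
We show that a strictly positive polynomial function on a compact real affine variety of dimension $d$ is a sum of $2^{d+4}$ squares of \emph{polynomial} functions, whatever its degree. Thus Schmüdgen's Positivstellensatz holds with Pfister's bound, up to a factor $16$. On a smooth compact surface, every non-negative polynomial function is a sum of $384$ squares. In particular, the coordinate ring of the $2$-sphere has finite Pythagoras number.
\end{abstract}

\maketitle

\section{Introduction}

Artin's solution of Hilbert's seventeenth problem writes a non-negative polynomial function on a real variety as a sum of squares of rational functions. It has been sharpened in two directions. Pfister \cite{Pf} controlled the number of terms: in dimension $d$, one needs at most $2^d$ squares. Schmüdgen \cite{Sm} got rid of the denominators: if the variety is compact and the function is strictly positive, squares of polynomial functions suffice. This article is about having both improvements at the same time.

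\begin{definition}
An \emph{affine algebra} is a finitely generated commutative $\R$-algebra $A$. We write $X(A)$ for its set of real points, with the Euclidean topology, and we call $A$ \emph{compact} when $X(A)$ is compact.

The set of sums of $k$ squares of elements of $A$ is denoted $\Sigma_k(A)$. The \emph{Pythagoras number} $p(A)$ is the least $k\leq\infty$ such that every sum of squares in $A$ is a sum of $k$ squares.
\end{definition}

The problem of carrying Pfister's bound from function fields to affine algebras was taken up by Choi, Dai, Lam and Reznick \cite{CDLR}, and their answers were mostly negative. The Pythagoras number is finite for curves. It is infinite for $\R[x,y]$, and it is infinite as soon as $X(A)$ has dimension at least $3$ (see also \cite{FRS}). The case of general surfaces was left open. Other surfaces with $p(A)=\infty$ have been found since \cite{BK}, but to our knowledge no affine algebra with a two-dimensional real locus was known to have finite Pythagoras number.

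On the positive side, Mahé \cite{Ma} obtained bounds of Pfister's type for strictly positive functions when denominators without real zeros are allowed. Scheiderer \cite{Sc06} proved that every non-negative polynomial function on a smooth compact surface is a sum of squares. In this theorem and in Schmüdgen's, and also in those of Reznick for spheres \cite{Re} and Dritschel for tori \cite{Dr}, the number of squares that one obtains depends on the function. The usual way of bounding it goes through the degrees of the summands, and from dimension $2$ on these are not bounded even in terms of the degree of the function \cite{Sc05}. For the analogous problem about squared moduli of holomorphic polynomials, no uniform bound exists \cite{DL}.

Our main result is the following (see corollary~\ref{cor:main} and theorem~\ref{th:surface}, and \S\ref{ss:certificates} for semi-algebraic sets).

\begin{theorem}\label{th:intro}
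Let $A$ be a reduced compact affine algebra of Krull dimension $d$.
\begin{enumerate}
\item Every $f\in A$ which is strictly positive on $X(A)$ is a sum of $2^{d+4}$ squares in $A$.
\item If $A$ is smooth and $d=2$, every $f\in A$ which is non-negative on $X(A)$ is a sum of $384$ squares in $A$. In particular $p(A)\leq 384$.
\end{enumerate}
\end{theorem}

By the results of \cite{CDLR} recalled above, part (2) fails without compactness, and it fails in dimension $3$. We make no claim that the constants are optimal.

The method resembles the device that Cazanave \cite{Ca} uses to study homotopy classes of rational functions. He completes a Bézout relation $AU+BV=1$ to a matrix in $\SL_2$ and multiplies such matrices. In this way a few obvious polynomial identities in one variable generate all the identities he needs. We treat the relation $v_1^2+\dots+v_M^2=1$ in a similar way, with orthogonal matrices in place of $\SL_2$. Our elementary matrices have poles, and the work consists in forming products in which the poles cancel.

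\subsection*{Overview}
\begin{itemize}
\item Section~\ref{s:denominators} collects the classical facts that we use. It also states a variant of Mahé's theorem, in which the denominator is the square norm of a short unimodular vector.
\item Section~\ref{s:core} contains the main argument. In \S\ref{ss:bezout} we attach rotations to Bézout relations in one variable, and in \S\ref{ss:admissible} we study their commutators. The main theorem, stated in \S\ref{ss:main}, is a Bézout relation with a quadratic correction. It implies theorem~\ref{th:intro}\,(1) by a direct computation, and it is proved in \S\ref{ss:proof}.
\item Section~\ref{s:related} draws further consequences. We treat functions with finitely many zeros in \S\ref{ss:zeros}, surfaces in \S\ref{ss:surfaces}, and the theorems of Schmüdgen and Reznick in \S\ref{ss:certificates}.
\item Appendix~\ref{s:appendix} proves the variant of Mahé's theorem.
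\end{itemize}

\section{Sums of squares with denominators}\label{s:denominators}

We gather here what can be obtained from Pfister's theorem when denominators are allowed. Compactness plays no role in this section.

\subsection{Classical facts}
All algebras are commutative $\R$-algebras. For column vectors $x,y\in B^k$ we put $\langle x,y\rangle=\sum x_iy_i$ and $|x|^2=\langle x,x\rangle$. A vector is \emph{unimodular} if its coordinates generate the unit ideal. A \emph{complex point} of $B$ is a morphism of $\R$-algebras $\chi:B\to\C$. Every maximal ideal of an affine algebra is the kernel of a complex point.

The next two theorems can be found in \cite{La}.

\begin{theorem}[Artin, Pfister]\label{th:pfister}
Let $B$ be an affine domain of dimension at most $d$. Suppose that $h\in B$ is non-negative at all real points outside some proper closed subset of $\mathrm{Spec}\,B$. Then $h$ is a sum of $2^d$ squares in the fraction field of $B$.
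\end{theorem}

\begin{theorem}[Hurwitz, Radon]\label{th:HR}
For every $k\geq1$ there is a bilinear map $\R^{2k}\times\R^{2^k}\to\R^{2^k}$ which multiplies the Euclidean norms. Hence, in any algebra $B$,
$$\Sigma_{2k}(B)\cdot\Sigma_{2^k}(B)\subset\Sigma_{2^k}(B).$$
\end{theorem}

We shall apply theorem~\ref{th:pfister} to algebras which are not domains, through the following lemma.

\begin{lemma}\label{lem:generic}
Let $\mathcal P$ be a set of minimal primes of an affine algebra $B$. Suppose that the image of $h\in B$ in the residue field of each $\mathfrak p\in\mathcal P$ is a non-zero sum of $k$ squares. Then $u^2h\in\Sigma_k(B)$ for some $u\in B$ lying in no $\mathfrak p\in\mathcal P$.
\end{lemma}

\begin{proof}
Invert all the elements which lie in no $\mathfrak p\in\mathcal P$. The resulting ring is a product of Artinian local rings with the given residue fields. In this ring we can therefore write $h=|z|^2(1+\nu)$, where $z$ has $k$ coordinates and $\nu$ is nilpotent. The element $1+\nu$ is a square. It remains to clear denominators.
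\end{proof}

\subsection{Denominators without real zeros}

\begin{proposition}\label{prop:mahe}
Let $A$ be an affine algebra of dimension at most $d$, and let $h\in A$ be bounded below on $X(A)$ by a positive constant. There is a unimodular vector $a\in A^{2d+2}$ such that $\lambda=|a|^2$ satisfies
$$\lambda^2h\in\Sigma_{2^{d+2}}(A).$$
Moreover, $\lambda$ can be chosen outside any given finite set of prime ideals.
\end{proposition}

The proof adapts the induction on dimension used by Mahé \cite{Ma}. It is independent of the rest of the article and is given in appendix~\ref{s:appendix}.

\section{Removing the denominators}\label{s:core}

The goal of this section is to get rid of the factor $\lambda^2$ in proposition~\ref{prop:mahe}. We first develop, in \S\ref{ss:bezout} and \S\ref{ss:admissible}, a way of constructing orthogonal matrices subject to congruence conditions. The main theorem and its proof follow in \S\ref{ss:main} and \S\ref{ss:proof}.

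In the first two subsections, $M\geq5$ is a fixed odd integer and $B$ is a reduced algebra with a fixed complex point $\chi$. If $\chi(\delta)\neq0$, the algebra $B[1/\delta]$ is again reduced and $\chi$ extends to it. We write $\Mat(B)$ for the square matrices of the relevant size with entries in $B$, and also for their images in a localization of $B$.

\begin{remark}\label{rem:lift}
Since $B$ is reduced, the ideal $\delta B$ injects into $B[1/\delta]$. So a matrix over $B[1/\delta]$ which belongs to $1+\delta\Mat(B)$ has a unique lift to $B$ congruent to $1$ modulo $\delta$. Any polynomial equation over $B$ which holds for this matrix and for the identity matrix holds for the lift. In particular, if the matrix preserves a quadratic form defined over $B$, or has determinant $1$, then the same is true of its lift.
\end{remark}

\subsection{Bézout relations and rotations}\label{ss:bezout}

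A vector $v$ with $|v|^2=1$ defines an orthogonal matrix, the reflection $r_v=1-2vv\tp$. The supply of such vectors comes from the following relation in one variable.

Let $P\in\R[T]$ and $V=\varepsilon P$. For $\varepsilon>0$ small enough, the polynomial $1-(1-T^2)V^2$ is positive on $[-1,1]$, hence on all of $\R$. It is then a sum of two squares in $\R[T]$:
\begin{equation}\label{eq:bezout}
U_1^2+U_2^2+(1-T^2)V^2=1.
\end{equation}
With $U=U_1+iU_2$, this is a Bézout relation between $U$ and $V$. Its matrix in the sense of \cite{Ca} is
$$\begin{bmatrix}U&-(1-T^2)V\\ V&\overline U\end{bmatrix}\in\SL_2(\C[T]).$$
Completing an identity by factoring a positive polynomial is the classical trick of Fejér and Riesz; it is used for maps between spheres in \cite{Tu}.

\begin{lemma}\label{lem:rotation}
Let $s\in B$ and $z\in B^{M-2}$ satisfy $s^2+|z|^2=1$ and $\chi(s)^2\neq1$. Let $P\in\R[T]$ satisfy $P(\chi(s))\neq0$. Then there is $g\in\SO_M(B)$ with $\chi(g)\neq1$ such that each entry of $g-1$ is the product of $P(s)$ and of a real polynomial in $s$ and $z$ of degree at most $3$ in $z$.
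\end{lemma}

\begin{proof}
Take relation~\eqref{eq:bezout}, with $\varepsilon$ so small that $U_1^2+U_2^2$ does not vanish at $\chi(s)$. The two vectors
$$v_\pm=\bigl(U_1(s),\,U_2(s),\,\pm V(s)z\bigr)\in B^M$$
have square norm $1$. Put $g=r_{v_+}r_{v_-}$, so that $g-1=r_{v_+}(r_{v_-}-r_{v_+})$. The matrix $r_{v_+}$ has degree at most $2$ in $z$. The diagonal blocks of $r_{v_-}-r_{v_+}$ vanish, and its other entries are the $4U_i(s)V(s)z_j$. One of these is non-zero at $\chi$, because $\chi(|z|^2)\neq0$.
\end{proof}

The point of the lemma is that the degree in $z$ does not depend on $P$. If $z$ has a denominator and $s$ has none, we can impose a congruence of arbitrarily high order on $g$ while its pole stays of bounded order.

\subsection{Admissible elements}\label{ss:admissible}

\begin{definition}
An element $\alpha\in B$ is \emph{admissible} in $B$ if there is $g\in\SO_M(B)$ with
$$g\equiv1 \pmod\alpha\qquad\text{and}\qquad\chi(g)\neq1.$$
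This forces $\chi(\alpha)\neq0$. We call $B$ \emph{rich} if, conversely, every $\alpha$ with $\chi(\alpha)\neq0$ is admissible.
\end{definition}

Units are admissible, and so are the divisors of an admissible element. The next lemma says that two matrices lose their poles in a commutator when each is close to $1$ along the pole of the other. Estimates of this kind are familiar from localization arguments in algebraic $K$-theory, as in \cite{Su}.

\begin{lemma}\label{lem:commutator}
Let $\alpha,\alpha',\delta,\delta'\in B$ with $\chi(\delta\delta')\neq0$. Let $g\in\SO_M(B[1/\delta])$ and $g'\in\SO_M(B[1/\delta'])$ satisfy $\chi(g)\neq1$, $\chi(g')\neq1$ and
$$\delta(g-1)\in\alpha\,\delta'^{\,3}\,\Mat(B),\qquad \delta'(g'-1)\in\alpha'\delta^3\,\Mat(B).$$
Then $\alpha\alpha'$ is admissible in $B$.
\end{lemma}

\begin{proof}
As $M$ is odd, the group $\SO_M(\C)$ is simple. So $\chi(g)$ does not commute with all the conjugates of $\chi(g')$. Since $\SO_M(\R)$ is Zariski dense in $\SO_M(\C)$, we may conjugate $g'$ by a real rotation and assume that $\chi(g)$ and $\chi(g')$ do not commute.

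Over $B[1/\delta\delta']$, the commutator $\gamma=gg'g^{-1}g'^{-1}$ satisfies $\chi(\gamma)\neq1$ and
$$\gamma-1=\bigl((g-1)(g'-1)-(g'-1)(g-1)\bigr)\,g\tp\, g'^{\,\mathsf t}.$$
The first factor lies in $\alpha\alpha'\delta^2\delta'^{\,2}\Mat(B)$. The other two lie in $\delta^{-1}\Mat(B)$ and $\delta'^{-1}\Mat(B)$. Thus $\gamma\in1+\alpha\alpha'\delta\delta'\Mat(B)$, and $\gamma$ lifts to $\SO_M(B)$ by remark~\ref{rem:lift}.
\end{proof}

\begin{corollary}\label{cor:local}
\begin{enumerate}
\item A product of admissible elements is admissible.
\item If $\delta$ is admissible in $B$ and $\alpha\in B$ is admissible in $B[1/\delta]$, then $\alpha$ is admissible in $B$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $\delta=\delta'=1$ in the lemma. For (2), let $g$ be a matrix showing that $\alpha$ is admissible in $B[1/\delta]$. Then $\delta^k(g-1)\in\alpha\Mat(B)$ for some $k$. By (1) there is $g'\in\SO_M(B)$ with $g'\equiv1\pmod{\delta^{3k}}$ and $\chi(g')\neq1$. Apply the lemma with $\delta^k$ in place of $\delta$, and with $\alpha'=\delta'=1$.
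\end{proof}

\begin{lemma}\label{lem:pencil}
Let $p,q\in\Sigma_2(B)$ satisfy $\chi(pq)\neq0$, and suppose that $p+q$ is admissible. Then $cp+c'q$ is admissible for all $c,c'\in\R$ such that $\chi(cp+c'q)\neq0$. In particular $p$ and $q$ are admissible.
\end{lemma}

\begin{proof}
In $B[1/(p+q)]$, put $s=(p-q)/(p+q)$. Then $1-s^2=4pq/(p+q)^2$ is a sum of two squares, and it is non-zero at $\chi$. Lemma~\ref{lem:rotation} with $P=c(1+T)+c'(1-T)$ shows that $P(s)=2(cp+c'q)/(p+q)$ is admissible in $B[1/(p+q)]$. Now use corollary~\ref{cor:local}\,(2).
\end{proof}

The following proposition takes us from one variable to several.

\begin{proposition}\label{prop:subalgebra}
Let $t_1,\dots,t_n\in B$ be such that $\chi(t_i)\neq0$ and $1+t_i^2$ is admissible for all $i$. Then every $\alpha\in\R[t_1,\dots,t_n]$ with $\chi(\alpha)\neq0$ is admissible.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of $x\in B$ such that $1+c^2x^2$ is admissible for almost all $c\in\R$, that is, for all but finitely many. It contains $\R$. By lemma~\ref{lem:pencil} with $p=1$ and $q=t_i^2$, it contains the $t_i$. By the same lemma with $p=1$ and $q=c^2x^2$, every $x\in\mathcal T$ with $\chi(x)\neq0$ is admissible. So it suffices to show that $\mathcal T$ is closed under sums and products.

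Let $x,y\in\mathcal T$, and suppose first that $\chi(x)\neq0$. For almost all $c$, the left-hand side of
$$(1+c^2x^2)(1+c^2y^2)=\Bigl(1+\tfrac{c^2}{2}(x+y)^2\Bigr)+\Bigl(\tfrac{c^2}{2}(x-y)^2+c^4x^2y^2\Bigr)$$
is admissible. The two terms on the right belong to $\Sigma_2(B)$. Their values at $\chi$ are non-zero polynomials in $c$, since $\chi(x-y)$ and $\chi(xy)$ cannot both vanish. By lemma~\ref{lem:pencil}, the first term is admissible for almost all $c$. Hence $x+y\in\mathcal T$.

Next fix $c_0\neq0$ such that $1+c_0^2y^2$ is admissible. The same argument, applied to
$$(1+c^2x^2)(1+c_0^2y^2)=\bigl(1+c^2c_0^2x^2y^2\bigr)+\bigl(c^2x^2+c_0^2y^2\bigr),$$
gives $xy\in\mathcal T$.

In particular, taking $x$ constant, we see that $\mathcal T$ is stable under adding a real number and under multiplying by one. The case $\chi(x)=0$ now follows from $x+y=((x+1)+y)-1$ and $xy=(x+1)y-y$.
\end{proof}

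\subsection{The main theorem}\label{ss:main}

A reduced affine algebra of dimension $0$ is a product of copies of $\R$ and $\C$, and there is nothing to prove about it. For the rest of this section, $A$ is a reduced compact affine algebra of dimension $d\geq1$, and we put
$$m=2^{d+2},\qquad N=2m+4.$$

A unimodular vector $a$ satisfies a Bézout relation $2\langle a,b\rangle=1$. The main theorem says that this relation can still be solved after adding a quadratic term with an arbitrary coefficient.

\begin{theorem}\label{th:main}
Let $a\in A^N$ be unimodular and let $\mu\in A$ be a non-zero-divisor. There exist $b\in A^N$ and $c\in A$ such that
$$2\langle a,b\rangle+\mu|b|^2+\mu^2c^2=1.$$
\end{theorem}

\begin{corollary}\label{cor:main}
Every $f\in A$ which is strictly positive on $X(A)$ is a sum of $2^{d+4}$ squares in $A$.
\end{corollary}

\begin{proof}
After multiplying $f$ by a positive constant, we have $f=1+h$ with $h\geq1$ on $X(A)$. We can also arrange that $h$ lies in no minimal prime, since each minimal prime excludes at most one constant. Proposition~\ref{prop:mahe} gives a unimodular $a\in A^{2d+2}$ such that $\lambda=|a|^2$ lies in no minimal prime and $\lambda^2h\in\Sigma_m(A)$.

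Extend $a$ by zeros and apply theorem~\ref{th:main} with $\mu=\lambda h$. Multiplying the relation by $h$ and adding $1$, we get
$$f=1+2h\langle a,b\rangle+h^2\lambda|b|^2+(hc)^2\lambda^2h.$$
Let $b''$ be the vector formed by the coordinates of $b$ of index greater than $2d+2$. Lagrange's identity turns the last equation into
$$f=\bigl(1+h\langle a,b\rangle\bigr)^2+h^2\!\!\sum_{i<j\leq2d+2}\!\!(a_ib_j-a_jb_i)^2+h^2\lambda|b''|^2+(hc)^2\lambda^2h.$$
The second term has $(d+1)(2d+1)\leq m-1$ squares. The vector $b''$ has at most $2m$ coordinates, so the third term lies in $\Sigma_{2m}(A)$ by theorem~\ref{th:HR}. The last term lies in $\Sigma_m(A)$. The total is at most $4m=2^{d+4}$.
\end{proof}

\begin{example}
Take for $A$ the ring of real trigonometric polynomials in $d$ variables. Grouping the squares in pairs, we find that a strictly positive trigonometric polynomial is a sum of $2^{d+3}$ squared moduli of complex trigonometric polynomials. This is the multivariate Fejér--Riesz theorem \cite{Dr} with a number of terms depending only on $d$.
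\end{example}

\subsection{Proof of theorem~\ref{th:main}}\label{ss:proof}

There are three steps. In \S\ref{sss:rich} we show that $A$ is rich at each of its complex points; this is where compactness is used. In \S\ref{sss:span} we deduce that every matrix over $A$ is a sum of orthogonal ones. In \S\ref{sss:shear} we use both facts to construct an isometry from which $b$ and $c$ can be read off.

Given a complex point $\chi$ of $A$, choose generators $t_1,\dots,t_n$ of $A$. Since $X(A)$ is compact, we may rescale and translate them so that
$$|t_j|\leq\tfrac12\ \text{ on } X(A)\qquad\text{and}\qquad\chi(t_j)\notin\{0,\pm1,\pm i\}.$$
By proposition~\ref{prop:mahe}, there are then $\lambda_j\in A$ and $z_j\in A^m$ with
\begin{equation}\label{eq:generators}
\lambda_j^2(1-t_j^2)=|z_j|^2,\qquad\chi(\lambda_j)\neq0.
\end{equation}

\subsubsection{Congruence subgroups}\label{sss:rich}

\begin{proposition}\label{prop:rich}
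Let $\chi$ be a complex point of $A$ and let $\alpha\in A$ satisfy $\chi(\alpha)\neq0$. There is $\gamma\in\SO_{m+3}(A)$ such that $\gamma\equiv1\pmod\alpha$ and $\chi(\gamma_{12})\neq0$.
\end{proposition}

\begin{proof}
We use \S\ref{ss:admissible} with $M=m+3$. Put $A_0=A$ and $A_j=A_{j-1}[1/(1+t_j^2)]$.

In $A_n$ the elements $1+t_j^2$ are units, hence admissible. Every element of $A_n$ is the product of a unit and of a polynomial in the $t_j$. So $A_n$ is rich by proposition~\ref{prop:subalgebra}.

Suppose that $A_j$ is rich, and let us show that $B=A_{j-1}$ is rich. We drop the index $j$ from $t_j$, $\lambda_j$ and $z_j$. Let $\beta\in B$ satisfy $\chi(\beta)\neq0$. Since $\beta\lambda^9$ is admissible in $A_j$, there are $g'\in\SO_M(A_j)$ and $k\geq1$ with $\chi(g')\neq1$ and
$$(1+t^2)^k(g'-1)\in\beta\lambda^9\,\Mat(B).$$
By~\eqref{eq:generators}, we can apply lemma~\ref{lem:rotation} over $B[1/\lambda]$ to $t$, $z/\lambda$ and $P=(1+T^2)^{3k}$. It gives $g\in\SO_M(B[1/\lambda])$ with $\chi(g)\neq1$ and
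$$\lambda^3(g-1)\in(1+t^2)^{3k}\,\Mat(B).$$
Lemma~\ref{lem:commutator}, with $\delta=\lambda^3$ and $\delta'=(1+t^2)^k$, shows that $\beta$ is admissible in $B$.

By descending induction, $A$ is rich. So there is $\gamma\in\SO_M(A)$ with $\gamma\equiv1\pmod\alpha$ and $\chi(\gamma)\neq1$. As $M$ is odd, $\chi(\gamma)$ is not a scalar matrix. Hence $\langle x,\chi(\gamma)y\rangle\neq0$ for some pair of real orthonormal vectors $x,y$. Conjugating $\gamma$ by a real rotation, we obtain $\chi(\gamma_{12})\neq0$.
\end{proof}

\subsubsection{Sums of orthogonal matrices}\label{sss:span}

Let $e_1,\dots,e_N$ be the standard basis of $A^N$. We let $\SO_{m+3}(A)$ act on the first $m+3$ coordinates, so that $m+1$ coordinates remain free.

\begin{proposition}\label{prop:span}
Every $N\times N$ matrix over $A$ is a sum of elements of $\Ort_N(A)$.
\end{proposition}

\begin{proof}
These sums form a subring $\mathcal R$ of $\Mat(A)$. Let $E_{ij}$ be the matrix units. A sum of two diagonal sign matrices gives $2E_{ii}\in\mathcal R$. So $\mathcal R$ contains $4E_{ii}\,g\,E_{jj}=4g_{ij}E_{ij}$ for every $g\in\Ort_N(\R)$, and therefore it contains $\Mat(\R)$. It follows that $\mathcal R=\Mat(A')$ for some subalgebra $A'$ of $A$.

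We claim that for each complex point $\chi$ there is $\eta\in A$ with $\chi(\eta)\neq0$ and $\eta A\subset A'$. The ideals $\eta A$ then add up to $A$, whence $A'=A$.

Fix an index $j$ in~\eqref{eq:generators} and drop it from the notation. By proposition~\ref{prop:rich}, choose $\gamma\in\SO_{m+3}(A)$ with $\gamma\equiv1\pmod{\lambda^5}$ and $\chi(\gamma_{12})\neq0$. For $k\geq0$, let $C_k$ and $S_k$ be the Chebyshev polynomials defined by $\cos k\theta=C_k(\cos\theta)$ and $\sin k\theta=S_k(\cos\theta)\sin\theta$. The vector
$$v=\bigl(C_k(t),\,S_k(t)z/\lambda\bigr),$$
placed in the last $m+1$ coordinates, has square norm $1$. Let
$$w=1-(e_1-v)(e_1-v)\tp\in\Ort_N(A[1/\lambda]).$$
This reflection exchanges $e_1$ and $v$, and it fixes $e_2,\dots,e_{m+3}$. Since $\lambda^2w\in\Mat(A)$, we have $w\gamma w\in1+\lambda\Mat(A)$. By remark~\ref{rem:lift}, this matrix lifts to $\Ort_N(A)$. Its second column is
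$$\gamma_{12}\,v+\sum_{i=2}^{m+3}\gamma_{i2}\,e_i.$$
As $\gamma_{12}\in\lambda A$, the entry of index $(m+4,2)$ of the lift is $\gamma_{12}C_k(t)$. This holds for all $k$ with the same $\gamma$. Hence $\gamma_{12}\,\R[t]\subset A'$.

Let $\eta$ be the product of the elements $\gamma_{12}$ so obtained for $j=1,\dots,n$. Since $A'$ is an algebra, it contains the product of $\eta$ by any monomial in the $t_j$. This proves the claim.
\end{proof}

\subsubsection{Lifting shears}\label{sss:shear}

Let $\mu\in A$, and consider on $A^N\oplus A$ the quadratic form
$$Q(x,c)=|x|^2+\mu c^2.$$
By an \emph{isometry} we mean a linear endomorphism which preserves $Q$. For $y\in A^N$, the shear
$$\tau_y(x,c)=\bigl(x,\,c+\langle y,x\rangle\bigr)$$
preserves $Q$ modulo $\mu$. It is a degenerate form of an Eichler transformation.

\begin{proposition}\label{prop:shear}
For every $y\in A^N$ there is an isometry congruent to $\tau_y$ modulo $\mu$.
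\end{proposition}

\begin{proof}
Let $Y$ be the set of vectors $y$ for which this holds. It contains $\mu A^N$. We have $\tau_y\tau_{y'}=\tau_{y+y'}$, and $g\tau_yg^{-1}=\tau_{gy}$ for $g\in\Ort_N(A)$. So $Y$ is closed under addition and stable under $\Ort_N(A)$. By proposition~\ref{prop:span}, it is stable under all matrices. Thus $Y=\mathfrak aA^N$ for an ideal $\mathfrak a$ containing $\mu$.

Suppose that $\mathfrak a\neq A$, and let $\chi$ be a complex point which kills $\mathfrak a$. The element $\beta=1+\mu$ satisfies $\chi(\beta)=1$. Over $A[1/\beta]$, let $\rho$ be the map which fixes $x_2,\dots,x_N$ and acts on the coordinates $(x_1,c)$ by
$$\frac1\beta\begin{bmatrix}1-\mu&-2\mu\\2&1-\mu\end{bmatrix}.$$
It preserves $Q$. Its inverse is obtained by changing the signs of the off-diagonal entries. Modulo $\mu$, it reduces to $\tau_{2e_1}$.

By proposition~\ref{prop:rich}, choose $\gamma\in\SO_{m+3}(A)$ with $\gamma\equiv1\pmod{\beta^3}$ and $\chi(\gamma_{12})\neq0$. Then $\rho^{-1}\gamma\rho\in1+\beta\Mat(A)$. By remark~\ref{rem:lift}, this matrix lifts to an isometry $\psi$ defined over $A$. Since $\beta\equiv1\pmod\mu$, the reduction of $\psi$ modulo $\mu$ can be computed over $A[1/\beta]$. We find
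$$\gamma^{-1}\psi\equiv\gamma^{-1}\,\tau_{-2e_1}\,\gamma\,\tau_{2e_1}=\tau_{2(e_1-\gamma\tp e_1)}\pmod\mu.$$
So $2(e_1-\gamma\tp e_1)$ belongs to $Y$, and its second coordinate $-2\gamma_{12}$ belongs to $\mathfrak a$. This contradicts $\chi(\gamma_{12})\neq0$.
\end{proof}

We can now prove theorem~\ref{th:main}. Choose $y\in A^N$ with $\langle y,a\rangle=-1$, and an isometry $\varphi$ congruent to $\tau_y$ modulo $\mu$. Since $\tau_y(a,1)=(a,0)$, we have
$$\varphi(a,1)=(a+\mu b,\,\mu c)$$
for some $b\in A^N$ and $c\in A$. Comparing the values of $Q$ gives
$$|a|^2+\mu=|a|^2+2\mu\langle a,b\rangle+\mu^2|b|^2+\mu^3c^2.$$
The theorem follows on subtracting $|a|^2$ and dividing by $\mu$.\qed

\section{Related bounds}\label{s:related}

Several known arguments reduce a question about sums of squares to the case of strictly positive functions. With corollary~\ref{cor:main}, they now yield bounds.
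\begin{itemize}
\item In \S\ref{ss:zeros}, we give a quantitative form of Scheiderer's local-global principle.
\item In \S\ref{ss:surfaces}, we bound the Pythagoras number of smooth compact surfaces.
\item In \S\ref{ss:certificates}, we treat semi-algebraic sets and positive definite forms.
\end{itemize}

\subsection{Functions with finitely many zeros}\label{ss:zeros}

Let $A$ be a reduced compact affine algebra of dimension $d$, and put $X=X(A)$. Apart from the counting, the arguments of this subsection are those of Scheiderer \cite{Sc03,Sc06}.

\begin{lemma}\label{lem:partition}
Let $a_1,\dots,a_r\in A$ be non-negative on $X$ and generate the unit ideal. Then $\sum\sigma_ia_i=1$ for some $\sigma_i\in A$ which are strictly positive on $X$.
\end{lemma}

\begin{proof}
Write $\sum c_ia_i=1$ and put $s=\sum a_i$, which is strictly positive on $X$. For any $p\in A$, the elements $\sigma_i=p+c_i(1-ps)$ satisfy $\sum\sigma_ia_i=1$. They are strictly positive when $p$ is uniformly close to $1/s$ on $X$. Such a $p$ exists by the Stone--Weierstrass theorem.
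\end{proof}

\begin{lemma}\label{lem:modf2}
Let $f\in A$ be non-negative on $X$, and suppose that its class lies in $\Sigma_k(A/(f^2))$. Then $f$ is a sum of $(k+1)2^{d+4}$ squares in $A$. If $k\leq2d+8$, it is a sum of $2^{d+5}$ squares.
\end{lemma}

\begin{proof}
By hypothesis $fu=|F|^2$ for some $F\in A^k$ and some $u\equiv1\pmod f$. The function $u$ is non-negative on $X$: it equals $|F|^2/f$ where $f>0$, and it equals $1$ where $f=0$. By lemma~\ref{lem:partition}, we have $1=\sigma u+\sigma'f$ with $\sigma$ and $\sigma'$ strictly positive. Hence
$$f=\sigma|F|^2+\sigma'f^2.$$
Apply corollary~\ref{cor:main} to $\sigma$ and $\sigma'$. For the second bound, use also theorem~\ref{th:HR}.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $B$ be an affine algebra of dimension at most $e$ with finitely many real points. Let $k\geq2$, and let $f\in B$ be a sum of $k$ squares in the completed local ring of each real point. Then $f$ is a sum of $k+\sum_{j=1}^e(2^j+1)$ squares in $B$.
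\end{lemma}

\begin{proof}
We argue by induction on $e$, using the identity $r=\bigl(\frac{r+1}2\bigr)^2-\bigl(\frac{r-1}2\bigr)^2$.

If $e=0$, then $B$ is a product of Artinian local rings. The hypothesis takes care of the factors with residue field $\R$. In the other factors $-1$ is a square, so every element is a sum of two squares.

Let $e\geq1$. By theorem~\ref{th:pfister}, the element $-1$ is a sum of $2^e$ squares in the function field of each component of dimension $e$. By lemma~\ref{lem:generic}, we have $-u^2\in\Sigma_{2^e}(B)$ for some $u$ such that $\dim B/(u^2)<e$. The identity above gives $u^2B\subset\Sigma_{2^e+1}(B)$. It remains to apply the induction hypothesis to $B/(u^2)$.
\end{proof}

Applying lemma~\ref{lem:finite} to $B=A/(f^2)$, and then lemma~\ref{lem:modf2}, we obtain the following.

\begin{theorem}
Let $f\in A$ be non-negative on $X$, with finitely many zeros in $X$. Suppose that $f$ is a sum of $k\geq2$ squares in the completed local ring of each of these zeros. Then $f$ is a sum of $(k+2^{d+1}+d)\,2^{d+4}$ squares in $A$.
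\end{theorem}

\subsection{The Pythagoras number of a compact surface}\label{ss:surfaces}

\begin{theorem}\label{th:surface}
Let $A$ be a smooth compact affine algebra of dimension $2$. Every $f\in A$ which is non-negative on $X(A)$ is a sum of $384$ squares in $A$.
\end{theorem}

\begin{proof}
We may assume that $A$ is a smooth domain of dimension at most $2$, and that $f\neq0$. Put $X=X(A)$.

Suppose first that $f$ has finitely many zeros in $X$. By a theorem of Bochnak and Risler \cite{BR}, a non-negative real analytic germ in at most two variables is a sum of two squares of analytic germs. So lemma~\ref{lem:finite} applies to $A/(f^2)$ with $k=2$ and $e=1$, and $f$ is a sum of $5$ squares modulo $f^2$. By lemma~\ref{lem:modf2}, it is a sum of $2^7=128$ squares in $A$.

In general, let $v_{\mathfrak p}$ be the order of $f$ along a prime $\mathfrak p$ of height one. If $v_{\mathfrak p}$ is odd, the closed subset defined by $\mathfrak p$ has finitely many real points. Indeed, it would otherwise have a smooth real point lying on no other component of the divisor of $f$, and $f$ would change sign there.

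Consider the invertible ideal $I=\prod\mathfrak p^{\lfloor v_{\mathfrak p}/2\rfloor}$, so that $f\in I^2$. Over a Noetherian ring of dimension at most $2$, an invertible module is generated by three elements \cite{Fo}. Let $\phi_1,\phi_2,\phi_3$ generate $I^{-1}$, choose $s_i\in I$ with $\sum s_i\phi_i=1$, and put $\Phi=\sum\phi_i^2$.

The elements $\phi_i^2f$ belong to $A$. They are non-negative on a dense subset of the manifold $X$, hence on $X$. If $g$ generates $I$ at a real point $x$, then
$$\Phi f=\Bigl(\sum(g\phi_i)^2\Bigr)\cdot\frac f{g^2}.$$
The first factor is positive at $x$. Near $x$, the second one vanishes only along the primes with $v_{\mathfrak p}$ odd. So $\Phi f$ has finitely many zeros in $X$.

The six elements $s_i^2\Phi$ and $s_i^2(\Phi+\phi_i^2)$ are sums of squares in $A$. The ideal they generate contains the $(s_i\phi_i)^2$, so it is the unit ideal. Lemma~\ref{lem:partition} gives strictly positive $\sigma_i,\sigma_i'$ with $\sum s_i^2\bigl(\sigma_i\Phi+\sigma_i'(\Phi+\phi_i^2)\bigr)=1$. Multiplying by $f$, we get
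$$f=\sum_{i=1}^3s_i^2f_i,\qquad f_i=(\sigma_i+\sigma_i')\,\Phi f+\sigma_i'\,\phi_i^2f.$$
Each $f_i$ is a non-negative element of $A$ with finitely many zeros in $X$. By the first case, $f$ is a sum of $3\cdot128$ squares.
\end{proof}

\begin{example}
\begin{enumerate}
\item The ring $\R[x,y,z]/(x^2+y^2+z^2-1)$ has Pythagoras number at most $384$. The ring $\R[x,y]$ has the same fraction field, and its Pythagoras number is infinite.
\item Every non-negative trigonometric polynomial in two variables is a sum of $192$ squared moduli of trigonometric polynomials.
\end{enumerate}
\end{example}

\subsection{Semi-algebraic sets and definite forms}\label{ss:certificates}

We end with two statements about ordinary polynomials. Without the bounds, they are the theorems of Schmüdgen \cite{Sm} and Reznick \cite{Re}.

\begin{theorem}
Let $g_1,\dots,g_r\in\R[x_1,\dots,x_n]$ be such that the set $K=\{g_1\geq0,\dots,g_r\geq0\}$ is compact. Every polynomial $f$ which is strictly positive on $K$ can be written
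$$f=\sum_{e\in\{0,1\}^r}\sigma_e\,g_1^{e_1}\cdots g_r^{e_r},$$
where each $\sigma_e$ is a sum of $2^{n+4}$ squares of polynomials.
\end{theorem}

\begin{proof}
We may assume that no $g_i$ is zero. The algebra $A=\R[x,y_1,\dots,y_r]/(y_i^2-g_i)$ is free over $\R[x]$, with basis the monomials $y^e$ for $e\in\{0,1\}^r$. It embeds in an étale $\R(x)$-algebra, so it is reduced. It is compact and has dimension $n$. By corollary~\ref{cor:main}, we have $f=\sum_jF_j^2$ in $A$, with $2^{n+4}$ terms. Write $F_j=\sum_eF_{j,e}\,y^e$ and compare the coefficients of the basis element $1$. This gives the formula, with $\sigma_e=\sum_jF_{j,e}^2$.
\end{proof}

\begin{theorem}
Let $f$ be a positive definite form in $n\geq2$ variables. For all large $k$, the form $(x_1^2+\dots+x_n^2)^kf$ is a sum of $2^{n+4}$ squares of forms.
\end{theorem}

\begin{proof}
By corollary~\ref{cor:main}, we have $f=|F|^2$ on the unit sphere, where $F$ is a vector of $2^{n+3}$ polynomials. Let $F_0$ and $F_1$ be the even and odd parts of $F$. Since $f$ is even, $f=|F_0|^2+|F_1|^2$ on the sphere.

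Let $2D$ be the degree of $|x|^{2k}f$. For $k$ large, we can multiply the monomials of $F_0$ and $F_1$ by powers of $|x|^2$ so as to obtain, in some order, a vector $G$ of forms of degree $D$ and a vector $H$ of forms of degree $D-1$. Then
$$|x|^{2k}f=|G|^2+|x|^2|H|^2,$$
because both sides are forms of degree $2D$ which agree on the sphere. By theorem~\ref{th:HR}, the last term is a sum of $2^{n+3}$ squares of forms.
\end{proof}

\appendix

\section{Mahé's induction}\label{s:appendix}

This appendix proves proposition~\ref{prop:mahe}. As in \cite{Ma}, one applies Pfister's theorem at the generic points and then passes to the zero locus of the denominator. We keep track of the shape of this denominator along the way.

\begin{lemma}
Let $A$, $d$ and $h$ be as in proposition~\ref{prop:mahe}, and let $\mathcal Q$ be a finite set of primes of $A$. There is a unimodular $a\in A^{2d+2}$ such that $|a|^2$ lies in no prime of $\mathcal Q$ and $|a|^2h$ is a sum of $n_d=2^{d+1}+2d+2$ squares.
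\end{lemma}

\begin{proof}
We argue by induction on $d$. We start from the zero ring, for which we take $d=-1$, the empty vector $a$, and $n_{-1}=0$. For $d\geq0$, put $k=\max(2^d,2)$, so that $n_d=n_{d-1}+k+2$.

After multiplying $h$ by a positive constant, we may assume that $h=1+h'$, where $h'$ is positive on $X(A)$ and lies in no minimal prime. By theorem~\ref{th:pfister} and lemma~\ref{lem:generic}, there are $z\in A^k$ and an element $u$ in no minimal prime such that
$$u^2h'=|z|^2.$$
The algebra $A/(u^2)$ has dimension at most $d-1$. Apply the induction hypothesis to it, with those primes of $\mathcal Q$ which contain $u$, and lift the result to $A$. We obtain $a'\in A^{2d}$, unimodular modulo $u^2$, together with $Z\in A^{n_{d-1}}$ and $r\in A$ such that
$$|a'|^2h=|Z|^2+u^2r.$$

Put $s=(r-1)/2$, so that $r+s^2=(s+1)^2$. For a non-zero real number $\kappa$, the vector $a=(a',\kappa u,su)$ is unimodular, and
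\begin{align*}
|a|^2h&=|Z|^2+u^2r+(\kappa^2+s^2)\,u^2(1+h')\\
&=|Z|^2+u^2(s+1)^2+\kappa^2u^2+(\kappa^2+s^2)|z|^2.
\end{align*}
Since $k$ is even, the two-square identity shows that the last term is a sum of $k$ squares. So $|a|^2h\in\Sigma_{n_d}(A)$.

Finally, let $\mathfrak q\in\mathcal Q$. If $u\in\mathfrak q$, then $|a|^2\equiv|a'|^2\not\equiv0$ modulo $\mathfrak q$. If $u\notin\mathfrak q$, then $|a|^2\in\mathfrak q$ for at most two values of $\kappa$. So almost every $\kappa$ is suitable.
\end{proof}

We have $n_d\leq2^{d+2}$, and $\lambda=|a|^2$ is a sum of $2d+2$ squares. By theorem~\ref{th:HR}, the element $\lambda^2h=\lambda\cdot\lambda h$ is therefore a sum of $2^{d+2}$ squares. This proves proposition~\ref{prop:mahe}.\qed

\begin{thebibliography}{CDLR}

\bibitem[BK]{BK} K. B{\l}achut and T. Kowalczyk, \emph{Sums of squares on hypersurfaces}, Results Math. \textbf{79} (2024).

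\bibitem[BR]{BR} J. Bochnak and J.-J. Risler, \emph{Le théorème des zéros pour les variétés analytiques réelles de dimension 2}, Ann. Sci. École Norm. Sup. (4) \textbf{8} (1975), 353--363.

\bibitem[Ca]{Ca} C. Cazanave, \emph{Algebraic homotopy classes of rational functions}, Ann. Sci. Éc. Norm. Supér. (4) \textbf{45} (2012), 511--534.

\bibitem[CDLR]{CDLR} M. D. Choi, Z. D. Dai, T. Y. Lam and B. Reznick, \emph{The Pythagoras number of some affine algebras and local algebras}, J. Reine Angew. Math. \textbf{336} (1982), 45--82.

\bibitem[DL]{DL} J. P. D'Angelo and J. Lebl, \emph{Pfister's theorem fails in the Hermitian case}, Proc. Amer. Math. Soc. \textbf{140} (2012), 1151--1157.

\bibitem[Dr]{Dr} M. A. Dritschel, \emph{On factorization of trigonometric polynomials}, Integral Equations Operator Theory \textbf{49} (2004), 11--42.

\bibitem[FRS]{FRS} J. F. Fernando, J. M. Ruiz and C. Scheiderer, \emph{Sums of squares in real rings}, Trans. Amer. Math. Soc. \textbf{356} (2004), 2663--2684.

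\bibitem[Fo]{Fo} O. Forster, \emph{Über die Anzahl der Erzeugenden eines Ideals in einem Noetherschen Ring}, Math. Z. \textbf{84} (1964), 80--87.

\bibitem[La]{La} T. Y. Lam, \emph{Introduction to quadratic forms over fields}, Grad. Stud. Math. \textbf{67}, Amer. Math. Soc., 2005.

\bibitem[Ma]{Ma} L. Mahé, \emph{Level and Pythagoras number of some geometric rings}, Math. Z. \textbf{204} (1990), 615--629.

\bibitem[Pf]{Pf} A. Pfister, \emph{Zur Darstellung definiter Funktionen als Summe von Quadraten}, Invent. Math. \textbf{4} (1967), 229--237.

\bibitem[Re]{Re} B. Reznick, \emph{Uniform denominators in Hilbert's seventeenth problem}, Math. Z. \textbf{220} (1995), 75--97.

\bibitem[Sc03]{Sc03} C. Scheiderer, \emph{Sums of squares on real algebraic curves}, Math. Z. \textbf{245} (2003), 725--760.

\bibitem[Sc05]{Sc05} C. Scheiderer, \emph{Non-existence of degree bounds for weighted sums of squares representations}, J. Complexity \textbf{21} (2005), 823--844.

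\bibitem[Sc06]{Sc06} C. Scheiderer, \emph{Sums of squares on real algebraic surfaces}, Manuscripta Math. \textbf{119} (2006), 395--410.

\bibitem[Sm]{Sm} K. Schmüdgen, \emph{The $K$-moment problem for compact semi-algebraic sets}, Math. Ann. \textbf{289} (1991), 203--206.

\bibitem[Su]{Su} A. A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. \textbf{11} (1977), 221--238.

\bibitem[Tu]{Tu} F.-J. Turiel, \emph{Polynomial maps and even dimensional spheres}, Proc. Amer. Math. Soc. \textbf{135} (2007), 2665--2667.

\end{thebibliography}

\end{document}
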